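\documentclass[a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\hh}{\tilde h}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
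\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Time-asymptotic stability of weak viscous bores\\ on a whole plane of arbitrary inclination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the three-dimensional free boundary Navier-Stokes equations with surface tension for a layer flowing down an unbounded no-slip plane. For every inclination below the vertical and every depth at which the flat layer is linearly stable, we construct bores of small height and prove that they are time-asymptotically stable under small, smooth, integrable perturbations. We assume neither transversal periodicity nor a mass condition, and neither the slope nor the Reynolds number has to be small. The hypothesis on the flat layer is verified for thin layers at every inclination. The proof combines an anti-derivative estimate at low transversal frequencies with a Poincar\'e inequality at the others. No gap separates the two ranges, and the main new step is to define the anti-derivative through the volume flux and the transversal diffusivity.
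\end{abstract}

\section{Introduction}

A layer of viscous incompressible fluid on an inclined plane obeys the three-dimensional (3D) free boundary Navier-Stokes (NS) equations
\begin{equation}\label{NS}
\begin{cases}
\p_t u+u\cdot\nabla u-\Delta u+\nabla p=\kappa e_1,\quad \dv u=0, & 0<y<h(x,t),\\
(pI-\D u)N=(h-\sigma\mathcal K(h))N,\quad \p_t h=u\cdot N, & y=h(x,t),\\
u=0, & y=0.
\end{cases}
\end{equation}
Here $x=(x_1,x_2)\in\R^2$, the $x_1$-axis points down the slope, $y$ is the distance from the plane, and
\[
\D u=\nabla u+\nabla u^T,\qquad N=(-\nabla h,1),\qquad \mathcal K(h)=\dv\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}.
\]
The density, the viscosity and the normal component of gravity are normalized to $1$, and $p$ is the gauge pressure plus $y$. The constant $\kappa>0$ is the tangent of the inclination angle and $\sigma>0$ is the surface tension.

For each constant depth $h$, the system \eqref{NS} has the flat Nusselt solution
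\[
u=\kappa\big(hy-\tfrac12y^2\big)e_1,\quad p=h,\qquad\text{with volume flux}\quad f(h)=\tfrac13\kappa h^3 .
\]
A \emph{bore} is a traveling wave $h^s(x_1-ct)$, $u^s(x_1-ct,y)$ with $u_2^s=0$, which tends to Nusselt solutions of different depths $h_\pm$ as $x_1\to\pm\infty$. Conservation of volume forces the Rankine-Hugoniot condition
\begin{equation}\label{RH}
f(h_\pm)=ch_\pm+b\qquad\text{for some constant } b .
\end{equation}
We ask whether bores exist at a given slope and Reynolds number, and whether they survive 3D disturbances.

\medskip

Rayleigh \cite{Ray} observed that a single inviscid layer cannot carry a bore. Viscous bores are classical in long-wave models, see Benney \cite{Ben} and Mei \cite{Mei}. Their transversal stability is a real issue, since fronts on an incline can break into fingers \cite{Hup,BB}. For the full equations, the stability theory has mostly concerned flat layers. Beale \cite{B84} treated the layer at rest. Benjamin \cite{Benj} and Yih \cite{Yih} found the long-wave threshold of the Nusselt solution. Its nonlinear stability was proved in \cite{NTW,Tice} for periodic perturbations of slow flows, and by Uecker \cite{Uec} for localized two-dimensional perturbations in the spectrally stable case.

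Traveling waves for \eqref{NS} are a more recent subject. Waves driven by a moving external force were constructed by Leoni-Tice \cite{LT}, and Banihashemi-Nguyen \cite{BN} proved the stability of a class of forced periodic waves for the Stokes system. For roll waves see Abraham-Wheeler \cite{AW}. The work closest to ours is that of Stevenson-Tice \cite{ST}. They constructed two-dimensional bores, both small and large, over a Navier-slip bottom in a shallow water limit in which the friction tends to zero; see \cite{MT} for a related Saint-Venant model. These works leave open both the no-slip problem and the stability of bores.

Our approach comes from shock theory. In one dimension the compression in a viscous shock is handled by passing to the anti-derivative of the perturbation \cite{MN,G86}. Yuan \cite{Yuan} extended this to planar compressible NS shocks in $\R\times\mathbb T^2$. His idea is to take the anti-derivative of the transversal zero mode only, and to absorb the compression term of the non-zero modes by the Poincar\'e inequality. For planar shocks in the whole space we refer to \cite{G89,HZ,Z,HX}.

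\medskip

In this paper we adapt the idea of \cite{Yuan} to the height of the free surface, and prove that weak bores exist and are stable on the whole plane whenever the flat layer is linearly stable. Three difficulties have to be overcome.
\begin{itemize}
\item[i)] The shear flow is not small, so the physical energy gives no control of the perturbation. From the spectral hypothesis on the flat layer we derive a resolvent estimate for every quantity except the undifferentiated height. The height appears on its right-hand side, multiplied by the strength of the bore.

\item[ii)] The transversal frequency $k$ ranges over $\R$. As $k\to0$ the Poincar\'e constant blows up, while for $k\neq0$ the usual anti-derivative does not decay. We replace it by
\[
\Phi=-\frac{q_1}{\lambda+k^2d_\perp(x_1)},
\]
where $q_1$ is the perturbation of the downslope flux, $\lambda$ is the Laplace variable and $d_\perp$ is the transversal diffusivity. (Rescaled fluxes replace integrated variables in a similar way in Evans function theory \cite{BHLZ}.) This works because the error in the law for the transversal flux carries an extra factor $k$.

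\item[iii)] Deformations of the front spread like solutions of the one-dimensional heat equation, which makes the quadratic terms critical. Our estimate also controls $\sup|\Phi|$, and hence admits forcing terms in $L^1_{x_1}$. This allows us to close the problem in a weighted supremum norm in frequency, of the type used in \cite{LJS}.
\end{itemize}

\textbf{Outline of the paper.} Section \ref{S2} contains the ansatz and the main result, Theorem \ref{Thm}. Section \ref{S3} collects the tools, and Section \ref{S4} rewrites \eqref{NS} on a fixed slab. The linear estimates are proved in Section \ref{S5}. They give the bore in Section \ref{S6} and its stability in Section \ref{S7}.

\medskip

\textbf{Notations.}
1) $S=\R^2\times(0,1)$ has coordinates $(x,z)$. For a vector $w$ we put $w_\parallel=(w_1,w_2)$.

2) $\norm\cdot$ and $(\cdot,\cdot)$ are the $L^2$ norm and product, $\jb\xi=(1+|\xi|^2)^{1/2}$, and a bar denotes complex conjugation. Functionals are extended antilinearly to complex test fields.

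3) $A\lesssim B$ means $A\le CB$. Before Section \ref{S7}, $C$ is independent of the strength $\delta$ and of all frequencies.

\section{Ansatz and main result}\label{S2}

Fix a depth $h_0>0$ and let $u^0(y)=\kappa(h_0y-y^2/2)$. Modes proportional to $e^{\lambda t+i\xi\cdot x}$ of the linearization of \eqref{NS} at this Nusselt solution solve the Orr-Sommerfeld problem
\begin{equation}\label{OS}
\begin{cases}
(\lambda+i\xi_1u^0)\dot u+(u^0)'\dot u_3e_1-\Delta\dot u+\nabla\dot p=0,\quad \dv\dot u=0, & 0<y<h_0,\\
(\dot pI-\D\dot u)e_3=(1+\sigma|\xi|^2)\eta e_3-\kappa\eta e_1,\quad (\lambda+i\xi_1u^0)\eta=\dot u_3, & y=h_0,\\
\dot u=0, & y=0,
\end{cases}
\end{equation}
with $\nabla=(i\xi,\p_y)$. We call the flat layer \emph{linearly stable} if
\begin{itemize}
\item[(S1)] $d:=\frac13h_0^3\big(1-\frac25\kappa^2h_0^3\big)>0$;
\item[(S2)] \eqref{OS} has no solution $(\eta,\dot u)\neq0$ with $\xi\in\R^2\setminus\{0\}$ and $\re\lambda\ge0$.
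\end{itemize}
Condition (S1) says that the Reynolds number $f(h_0)$ is below the Benjamin-Yih value $5/(6\kappa)$. The following lemma is proved in Appendix \ref{AppA}.

\begin{Lem}\label{Lem-thin}
Given $\sigma,h_*>0$, there is $c_*>0$ such that (S1) and (S2) hold whenever $h_0\le h_*$ and $\kappa(1+\kappa)h_0^3\le c_*$. In particular, for every $\kappa$ and $\sigma$ they hold for all small $h_0$.
\end{Lem}

\textbf{Ansatz.} Let $h_\pm=h_0\mp\delta/2$ with $\delta>0$ small, and define $c=\kappa(h_0^2+\delta^2/12)$ and $b$ by \eqref{RH}. When $\delta=0$ we give $c$ and $b$ their limiting values. Set
\begin{equation}\label{ansatz}
\hh(x_1)=h_0-\frac\delta2\tanh\frac{\kappa h_0\delta x_1}{2d},\qquad a=f'(\hh)-c,\qquad d_\perp=\tfrac13\hh^3 .
\end{equation}
Since $f(h)-ch-b=\frac\kappa3(h-h_-)(h-h_+)(h+2h_0)$, direct calculation gives, for each $j\ge1$,
\begin{equation}\label{prof}
\begin{gathered}
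f(\hh)-c\hh-b=(d+O(\delta))\hh',\qquad |\hh^{(j)}|\lesssim|\hh'|\lesssim\delta^2,\qquad \norm{\hh'}_{L^1}=\delta,\qquad\norm{\hh'}\lesssim\delta^{3/2},\\
|a|\lesssim\delta,\qquad a'<0,\qquad a^2+|a'|\gtrsim\delta^2 .
\end{gathered}
\end{equation}

To compare velocities defined in different domains, fix a radial $\varsigma\in C_c^\infty(\R^2)$ with integral $1$ and put
\begin{equation}\label{flat}
E\psi(x,z)=\int\varsigma(x')\psi(x-(1-z)x')\,dx',\qquad \theta=zEh,\qquad \Theta_h(x,z)=(x,\theta).
\end{equation}
If $h$ is close to $h_0$ in $W^{1,\infty}$, then $\Theta_h$ maps $S$ diffeomorphically onto the fluid domain.

\begin{Thm}\label{Thm}
Let $\kappa,\sigma,h_0>0$ satisfy (S1) and (S2). There is $\delta_0>0$ such that the following holds for $0<\delta\le\delta_0$.
\begin{itemize}
\item[1)] The system \eqref{NS} has a bore $(h^s,u^s)$ with depths $h_\pm$ and speed $c$. It is smooth, its derivatives of all orders are bounded, and $\norm{h^s-\hh}_{H^4(\R)}\lesssim\delta^{3/2}$.

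\item[2)] There is $\nu_0=\nu_0(\delta)>0$ with the following property. Let $u^\ini$ be divergence free in $\{0<y<h^\ini\}$, vanish at $y=0$, and have zero tangential stress at $y=h^\ini$. Assume that
\[
\nu:=\norm{h^\ini-h^s}_{W^{14,1}(\R^2)}+\norm{u^\ini\circ\Theta_{h^\ini}-u^s\circ\Theta_{h^s}}_{W^{14,1}(S)}\le\nu_0 .
\]
Then \eqref{NS} has a global strong solution with data $(h^\ini,u^\ini)$, unique in the class described at the end of Section \ref{S7}. In the frame moving with speed $c$, the quantity
\[
\mathbf e(t)=\norm{h-h^s}_{H^{9/2}(\R^2)}+\sum_{j\le3}\norm{\nabla_x^j(u\circ\Theta_h-u^s\circ\Theta_{h^s})}_{H^1(S)}
\]
satisfies
\begin{equation}\label{behavior}
\lim_{t\to+\infty}\mathbf e(t)=0,\qquad \norm{\mathbf e}_{L^r(0,+\infty)}\le C_{r,\delta}\,\nu\quad\text{for }4<r\le\infty .
\end{equation}
In particular, the height and the velocity converge uniformly to those of the bore.
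\end{itemize}
\end{Thm}

\begin{Rem}
By Lemma \ref{Lem-thin}, every incline below the vertical carries stable bores. Outside the range of that lemma, (S2) is a hypothesis, but it concerns the flat layer only. Some such hypothesis is needed: if \eqref{OS} has a growing mode, then for small $\delta$ the end states of the bore are themselves linearly unstable.
\end{Rem}

\begin{Rem}
The added volume $\int(h^\ini-h^s)\,dx$ need not vanish. In contrast with the periodic setting of \cite{Yuan}, it causes no shift of the limiting wave, because it can spread along an infinite front. The range $r>4$ corresponds to the $L^2$ decay $t^{-1/4}$ of the one-dimensional heat kernel. We do not prove a pointwise rate.
\end{Rem}

\begin{Rem}
The theorem does not cover strong bores, the case $\sigma=0$, or the slip regime of \cite{ST}. The index $14$ has not been optimized.
\end{Rem}

\section{Preliminaries}\label{S3}

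We use two classical facts, see \cite{B81,ADN}. The first is Korn's inequality $\norm u_{H^1}\lesssim\norm{\D u}$ for fields in a slab which vanish on the bottom. The second is Stokes regularity. In a layer with $C^{j+3}$ boundary, consider a weak solution of the Stokes system with no slip on the bottom, a force in $H^j$ and a prescribed stress in $H^{j+1/2}$ on the top. Then the velocity is in $H^{j+2}$ and the pressure is in $H^{j+1}$, locally up to the boundary and with the corresponding local estimates.

\medskip
\textbf{Norms at a fixed transversal frequency.} We identify $\phi(x_1,z)e^{ikx_2}$ with $\phi$. Thus $\p_2=ik$, and integrals are taken in $(x_1,z)$ only. Put
\[
\norm\phi_{\LL_0}=\norm{\jb{\p_1}^3\phi},\qquad \norm\phi_{\LL_1}=\norm{(\phi,\nab\phi)}_{\LL_0},\qquad |\eta|_r=\norm{\jb{\p_1}^3\jb{\nabla_x}^r\eta}_{L^2(\R)},
\]
and note that $\LL_1\subset L^\infty_zH^3_{x_1}$. Let $V$ be the space of divergence free $H^1$ fields vanishing at $z=0$. For $w\in V$ write
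\[
q(w)=\int_0^1w_\parallel\,dz,\qquad \tr w=w_3|_{z=1}=-\dv_xq(w).
\]
For $\re\lambda\ge0$, a pair $U=(\eta,w)$ and a functional $F$, define
\begin{gather*}
\cD_\lambda(U)=\norm w_{\LL_1}+|\lambda|^{1/2}\norm w_{\LL_0}+|\nabla\eta|_{1/2},\qquad \norm U_\lambda=\cD_\lambda(U)+\norm\eta,\\
\norm F^*_\lambda=\sup_{\varphi\in V}\frac{|F(\jb{\p_1}^3\varphi)|}{\norm\varphi_{H^1}+|\lambda|^{1/2}\norm\varphi}.
\end{gather*}

The operator $E$ has symbol $\hat\varsigma((1-z)\xi)$, and $\p_zE\psi$ is an operator of the same type applied to $\nabla\psi$. For a Schwartz function $m$ we have $\int_0^1|m((1-z)\xi)|^2dz\lesssim\jb\xi^{-1}$. Hence
\begin{equation}\label{ext}
\norm{\nabla^jE\psi}_{\LL_0}\lesssim|\psi|_{j-1/2},\qquad \norm{E\psi-\psi}_{\LL_1}+\norm{\nabla E\psi}_{\LL_1}\lesssim|\nabla\psi|_{1/2}.
\end{equation}
Let $P(z)=(3z^2-z^3)/2$. For $\psi=(\psi_1,\psi_2)(x)$, the fields
\[
\cP[\psi]=(P'\psi,-P\dv\psi),\qquad \cB[\psi]=(\p_z(PE\psi),-P\dv_xE\psi)
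\]
are divergence free, vanish at $z=0$ and have flux $\psi$. Moreover
\begin{equation}\label{PB}
\norm{\cB[\psi]}_{\LL_j}\lesssim|\psi|_{j+1/2}\quad(j=0,1),\qquad \int_0^1P''\p_z\phi\,dz=3\int_0^1\phi\,dz\quad\text{if }\phi(0)=0 .
\end{equation}

\textbf{A norm for the anti-derivative.} For $|\lambda|,|k|\le1$ and functions of $x_1$, let
\begin{gather*}
\norm\psi_\cT=\delta^{1/2}\norm\psi_{L^\infty}+\norm{\psi'}_{H^1}+(|\lambda|+|k|)\norm\psi,\\
[\phi]=\sup_{\psi\in H^2}\frac{|(\phi,\psi)|}{\norm\psi_\cT},\qquad [F]=\max_{i=1,2}\sup_{\psi\in H^2}\frac{|F(\cP[\psi e_i])|}{\norm\psi_\cT}.
\end{gather*}
For other $(\lambda,k)$ we set $[F]=0$. Put $\mm(\alpha)=\norm\alpha_{L^\infty}+\delta^{-1/2}\norm{\alpha'}_{H^1}$. The Leibniz rule and $\norm\psi_{L^\infty}^2\le\norm\psi\norm{\psi'}$ give
\begin{equation}\label{rules}
\begin{gathered}
{}[\phi]\le\delta^{-1/2}\norm\phi_{L^1},\qquad [\phi']+[k\phi]+[\lambda\phi]\lesssim\norm\phi,\qquad [\alpha\phi]\lesssim\mm(\alpha)[\phi],\\
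\norm{\alpha\psi}_\cT\lesssim\mm(\alpha)\norm\psi_\cT,\qquad \norm\psi_\cT\lesssim(\delta+|\lambda|+|k|)\norm\psi+\norm{\psi'}_{H^1}.
\end{gathered}
\end{equation}
By \eqref{prof}, $\mm(a)\lesssim\delta$, and smooth functions of $\hh$ satisfy $\mm\lesssim1$.

\medskip

The next lemma concerns a layer of depth $\ell$ at rest and a single horizontal frequency $\xi\ne0$. Let $V_\xi$ consist of the fields in $H^1(0,\ell)$ with $u(0)=0$ and $i\xi\cdot u_\parallel+u_3'=0$. Write
\[
\norm u_{\xi,\lambda}^2=\norm{u'}^2+(\jb\xi^2+|\lambda|)\norm u^2,\qquad\norm u_\xi=\norm u_{\xi,0},\qquad \zeta=|\xi|\jb\xi^{1/2}|\eta|,
\]
and let $\norm\cdot^*_{\xi,\lambda}$ be the dual norm.

\begin{Lem}\label{Lem-rest}
Let $R,\sigma'>0$ and $\re\lambda\ge0$. Suppose that $u\in V_\xi$ and, for all $\varphi\in V_\xi$,
\begin{equation}\label{rest}
\lambda\eta=u_3(\ell),\qquad R\lambda(u,\varphi)+\tfrac12(\D u,\D\varphi)+(1+\sigma'|\xi|^2)\eta\bar\varphi_3(\ell)=F(\varphi).
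\end{equation}
Then $\norm u_\xi+\zeta\lesssim\norm F^*_{\xi,0}$, with a constant depending only on $\ell$, an upper bound for $R$ and a lower bound for $\sigma'$. If $R=1$ and $\sigma'=\sigma$, then also $\norm u_{\xi,\lambda}+\zeta\lesssim\norm F^*_{\xi,\lambda}$.
\end{Lem}

\begin{proof}
For $\varphi=u$ the boundary term is $(1+\sigma'|\xi|^2)\bar\lambda|\eta|^2$. Taking real parts and using Korn's inequality gives $\norm u_\xi^2\lesssim|F(u)|$.

Let $\varphi^\eta$ be the field $\cB[i\xi\jb\xi^{-1}\eta]$, rescaled to depth $\ell$ with the same flux. Then $\varphi^\eta_3(\ell)=|\xi|^2\jb\xi^{-1}\eta$ and
\[
\norm{\varphi^\eta}_\xi\lesssim\zeta,\qquad |\lambda|\norm{\varphi^\eta}\lesssim\jb\xi^{1/2}|u_3(\ell)|\lesssim\norm u_\xi .
\]
In particular $\norm{\varphi^\eta}_{\xi,\lambda}\lesssim\zeta+\norm u_\xi$. Testing with $\varphi^\eta$ gives $\zeta^2\lesssim\norm u_\xi^2+|F(\varphi^\eta)|$, and the first claim follows.

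Finally, $|u_3(\ell)|\lesssim|\xi|\jb\xi^{-3/2}\norm u_\xi$. So for $R=1$ and $\sigma'=\sigma$ the choice $\varphi=u$ also gives $|\lambda|\norm u^2\lesssim\norm u_\xi^2+\zeta^2+|F(u)|$. Together with the previous inequalities this proves the second claim.
\end{proof}

\begin{Lem}\label{Lem-conv}
For $(\tau,k)\in\R^2$ let $\varrho=\min\{1,(|\tau|+k^2)^{1/2}\}$ and $\omega=\jb\tau^{-3/2}\jb k^{-4}$. Then
\begin{gather*}
(\varrho^{-2}\omega)*(\varrho^{-2}\omega)\lesssim\varrho^{-1}\omega,\qquad (\varrho^{-2}\omega)*(\jb\tau^{1/2}\omega)\lesssim\jb\tau^{1/2}\omega,\\
\norm{\jb k^3\varrho^{-2}\omega}_{L^2_k}\lesssim\min\{|\tau|^{-3/4},|\tau|^{-3/2}\}.
\end{gather*}
\end{Lem}

\begin{proof}
Let $r=|\tau|^{1/2}+|k|$, so that $\varrho^{-2}\omega\lesssim\omega+r^{-2}\mathbf 1_{r\le1}$. The function $r$ defines a metric whose balls of radius $t$ have measure $Ct^3$. Hence $r^{-2}$ is locally integrable and, by homogeneity, $r^{-2}*r^{-2}\lesssim r^{-1}$. The other convolutions follow from $\jb k^{-4}*\jb k^{-4}\lesssim\jb k^{-4}$ and $\jb\tau^{-3/2}*\jb\tau^{-\gamma}\lesssim\jb\tau^{-\gamma}$ for $\gamma=1,\frac32$. The last claim follows from $\int(|\tau|+k^2)^{-2}dk=C|\tau|^{-3/2}$.
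\end{proof}

\section{Reformulated problem}\label{S4}

Replace $x_1$ by $x_1-ct$, without changing $u$. As in \cite{B84}, we write $u\circ\Theta_h=Mv$, where
\[
Mv=\theta_z^{-1}\big(v_\parallel,\ \theta_zv_3+\nabla_x\theta\cdot v_\parallel\big).
\]
Then $\dv u=0$ is equivalent to $\dv v=0$, and $u\cdot N=v_3$ on the surface. Our unknowns are $h$ and
\[
\mathbf w=v-\cB[(ch+b)e_1].
\]
The kinematic condition becomes $\p_th=\tr\mathbf w$, and the two end states are $(h_\pm,0)$.

Let $\nabla^\theta$, $\D^\theta$, $\p_t^\theta$ be the Eulerian derivatives written in the variables $(x,z,t)$. Put $u=Mv$ and $\mathbf n=\nabla_x\theta/\sqrt{1+|\nabla_x\theta|^2}$. Let $\varphi$ be divergence free, zero at $z=0$ and of bounded support. Testing the momentum equation with $M\varphi$, and writing the surface terms as integrals over $S$, we obtain
\begin{equation}\label{weak}
\begin{aligned}
\int_S\Big\{&\theta_z\big(\p_t^\theta u+(u-ce_1)\cdot\nabla^\theta u\big)\cdot M\varphi+\tfrac12\theta_z\D^\theta u:\D^\theta(M\varphi)\\
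&+\nabla h\cdot\varphi_\parallel-\kappa\varphi_1+\sigma\big(\p_z\mathbf n\cdot\nabla_x\varphi_3-\dv_x\mathbf n\,\p_z\varphi_3\big)\Big\}=0 .
\end{aligned}
\end{equation}
We replace every $\p_th$ in \eqref{weak} by $\tr\mathbf w$. With $\G(h)=\theta_zM^TM$, the problem takes the form
\begin{equation}\label{abstract}
\p_th=\tr\mathbf w,\qquad (\G(h)\p_t\mathbf w,\varphi)+\cS(h,\mathbf w)(\varphi)=0,
\end{equation}
where $\cS$ contains no time derivatives.

\medskip
\textbf{Structure of $\cS$.} The integrand of $\cS$ depends on two groups of arguments:
\begin{itemize}
\item the \emph{first kind}: $\nabla\theta$, $v$ and $\p_t\theta=zE\tr\mathbf w$;
\item the \emph{second kind}: the gradients of these, $\nabla h$, and $\p_t(v-\mathbf w)=c\cB[(\tr\mathbf w)e_1]$.
\end{itemize}
It is analytic in the first kind and polynomial in the second. The degree in the second kind is at most two in the coefficient of $\varphi$, and at most one in that of $\nabla\varphi$.

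For constant $h$ and $\mathbf w=0$, all the arguments vanish except
\[
\theta_z=h,\qquad v_1=(ch+b)P',\qquad\p_zv_1=(ch+b)P''.
\]
In general, let $Z$ be the list of arguments minus these values, evaluated at $h(x)$. Then $Z=Z(\nabla h,\mathbf w)$ is linear and commutes with horizontal translations. At $Z=0$ the integrand equals $(c+b/h)P''(h^{-2}\p_z\varphi_1+\p_1\varphi_3)-\kappa\varphi_1$. We apply \eqref{PB} to the term with $\p_z\varphi_1$, and integrate the term with $\p_1\varphi_3$ by parts. This gives
\begin{equation}\label{struct}
\cS(h,\mathbf w)(\varphi)=\int_S g(h)\varphi_1+A(z,h,Z)\cdot\varphi+B(z,h,Z):\nabla\varphi,\qquad g(h)=-\frac{3}{h^3}\big(f(h)-ch-b\big),
\end{equation}
where $A$ and $B$ vanish at $Z=0$.

Let $Y=(h-\hh,Z)$, and count $h-\hh$ as an argument of the first kind. Let $\norm Y_\LL$ be the sum of the $\LL_1$ norms of the entries of the first kind and the $\LL_0$ norms of the others. A perturbation $U=(\eta,w)$ of $(h,\mathbf w)$ changes $Y$ by $Y(U)=(\eta,Z(\nabla\eta,w))$. By \eqref{ext} and the trace theorem,
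\[
\norm{Z(\nabla\eta,w)}_\LL\lesssim\cD_0(U),\qquad\norm{Y(U)}_\LL\lesssim\norm U_0 .
\]
Expanding at $Y=0$, we write
\begin{equation}\label{series}
\cS(h,\mathbf w)(\varphi)=\int_Sg(\hh)\varphi_1+\sum_{n\ge1}\cS_n(Y,\dots,Y)(\varphi),\qquad \G(h)=\sum_{n\ge0}\G_n(Y,\dots,Y).
\end{equation}

\begin{Lem}\label{Lem-multi}
Let $Y_1,\dots,Y_n$ and $\phi$ have arbitrary transversal frequencies, measure each product at the sum of the frequencies, and put $\Pi=\prod\norm{Y_j}_\LL$. Then for $n\ge1$,
\[
\norm{\cS_n(Y_1,\dots,Y_n)}^*_0\le C^n\Pi,\qquad \norm{\G_n(Y_1,\dots,Y_n)\phi}_{\LL_0\cap L^1}\le C^n\Pi\norm\phi_{\LL_0}.
\]
For $n\ge2$ we also have $[\cS_n(Y_1,\dots,Y_n)]\le C^n\delta^{-1/2}\Pi$.
\end{Lem}

\begin{proof}
The Taylor coefficients are functions of $(z,\hh)$. By Cauchy's estimates their norms in $L^\infty_zW^{3,\infty}_{x_1}$ are at most $C^n$. Since $H^3(\R)$ is an algebra and $\LL_1\subset L^\infty_zH^3$, the degree restrictions put the coefficient of $\varphi$ in $L^1_zH^3$ and that of $\nabla\varphi$ in $L^2_zH^3$. This gives the first bound, because $H^1\subset L^\infty_zL^2_{x_1}$.

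For $n\ge2$, place two factors, including all those of the second kind, in $L^2$ and the others in $L^\infty$. Both coefficients are then in $L^1$ as well. The field $\cP[\psi e_i]$ and its gradient are $O(|\psi|+|\psi'|+|\psi''|)$, so the last bound follows. The bound for $\G_n$ is proved in the same way, since $\G$ involves only arguments of the first kind.
\end{proof}

For $|k|\le1$ we identify the spaces $V$ for different $k$ through the horizontal components, using $w_3=-\int_0^z(\p_1w_1+ikw_2)$. The norms are uniformly equivalent, and $Y(U)$ and $(\varphi,\nabla\varphi)$ depend smoothly on $k$. We call $U$ \emph{even} if $w_2=0$ and \emph{odd} if $\eta=w_1=0$, and likewise for test fields. The following description of long waves is proved in Appendix \ref{AppB}.

\begin{Lem}\label{Lem-long}
Let $|\lambda|,|k|\le1$. There is a smooth function $\iota=\iota(z,\hh)$ such that
\begin{equation}\label{long}
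\begin{aligned}
\cS_1(\phi,Z(\nabla\eta,w))(\varphi)={}&\int g'(\hh)\phi\bar\varphi_1+\hh^{-3}\p_zw_\parallel\cdot\p_z\bar\varphi_\parallel+\nabla\eta\cdot\bar\varphi_\parallel+\iota\,\p_1\eta\,\bar\varphi_1\\
&+\mathcal R(\nabla\eta,w)(\varphi),
\end{aligned}
\end{equation}
and the following hold.
\begin{itemize}
\item[1)] $[\mathcal R(\nabla\eta,w)]\lesssim|\nabla\eta|_{1/2}+\norm w_{\LL_1}$. If $\delta=0$, then at a single frequency $|\xi|\le1$ we have $|\mathcal R(\varphi)|\lesssim|\xi|(|\xi\eta|+\norm w_\xi)\norm\varphi_\xi$.
\item[2)] $d_\perp\big(1+\int_0^1\iota P'dz\big)=d+\alpha$ with $\mm(\alpha)\lesssim\delta$, and $\alpha=0$ if $\delta=0$.
\item[3)] If $U$ is even, then $|\cS_1(Y(U))(\cP[\psi e_2])-ik(\eta,\psi)|\lesssim|k|\norm U_0\norm\psi_\cT$.
\end{itemize}
\end{Lem}

\textbf{The linear problem.} Fix $C_1\ge0$. A \emph{background} is a state $(\hh,0)+U^s$, where $U^s$ is real, even, independent of $x_2$, and $\norm{U^s}_0\le C_1\delta^{3/2}$. Its vector $Y^s$ satisfies $\norm{Y^s}_\LL\lesssim\delta^{3/2}$. Let $\G^s$ and $\cL$ be the value of $\G$ and the derivative of $\cS$ there, and put
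\[
\cA U=\lambda(\G^sw,\cdot)+\cL U .
\]
By Lemma \ref{Lem-multi}, $\norm{\cA U}_\lambda^*\lesssim\norm U_\lambda$ and
\begin{equation}\label{loc}
\cL U=\cS_1(Y(U))+\cL^{\rm loc}U,\qquad \norm{\cL^{\rm loc}U}_0^*+[\cL^{\rm loc}U]\lesssim\delta\norm U_0 .
\end{equation}
The reflection $x_2\mapsto-x_2$ preserves the integrand of \eqref{struct} and the background. Hence, at $k=0$, the integrands of $\cS_1$, $\cL^{\rm loc}$ and $\cA$ vanish whenever $U$ and $\varphi$ have opposite parity.

\begin{Prop}[A priori estimates]\label{Prop}
Assume (S1) and (S2), and let $\delta$ be small depending on $C_1$. Let $\re\lambda\ge0$, $k\in\R$ and $\Lambda_0:=|\lambda|+k^2>0$. If $|\mu|_{1/2}+\norm F^*_\lambda<\infty$, then the problem
\begin{equation}\label{res}
\lambda\eta-\tr w=\mu,\qquad\cA U=F
\end{equation}
has a unique solution with $\norm U_\lambda<\infty$. It satisfies
\begin{equation}\label{main}
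\norm U_\lambda\lesssim\Gamma:=\Big(1+\frac{|k|}{\Lambda_0}\Big)\big(\norm F_\lambda^*+[F]\big)+\frac{\jb\lambda^{1/2}}{\Lambda_0}\big(|\mu|_{5/2}+\delta^{-1/2}\norm\mu_{L^1}\big).
\end{equation}
Moreover, for $\Lambda_0\ge\gamma>0$,
\begin{equation}\label{crude}
\norm U_\lambda\le C_\gamma\big(\norm F^*_\lambda+|\mu|_{1/2}\big).
\end{equation}
\end{Prop}

\section{A priori estimates}\label{S5}

We prove Proposition \ref{Prop} in three lemmas. The first is the only place where (S2) is used.

\begin{Lem}\label{Lem-diss}
If $\re\lambda\ge0$, $k\in\R$ and $\lambda\eta=\tr w$, then
\begin{equation}\label{diss}
\cD_\lambda(U)\lesssim\norm{\cA U}^*_\lambda+\delta\norm\eta .
\end{equation}
\end{Lem}

\begin{proof}
Let $\cA^0$ be the operator for $\delta=0$. It is the linearization at the Nusselt solution $(h_0,0)$ in the frame with speed $c_0=f'(h_0)$. By Lemma \ref{Lem-multi} and \eqref{prof},
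\begin{equation}\label{close}
\norm{(\cA-\cA^0)U}^*_\lambda\lesssim\delta\norm U_\lambda .
\end{equation}
By Plancherel's theorem it is therefore enough to prove, for each $\xi=(\xi_1,k)\ne0$ and with $F=\cA^0U$, that
\begin{equation}\label{fiber}
\norm w_{\xi,\lambda}+\zeta\lesssim\norm F^*_{\xi,\lambda}.
\end{equation}

\emph{Step 1: $|\xi|\le r$, with $r$ small.} Here $g'(h_0)=0$, $\zeta\sim|\xi\eta|$ and $\norm w_\xi\sim\norm{\p_zw_\parallel}$. Take $\varphi=w$ and use Lemma \ref{Lem-long}. The term with $\lambda$ and the viscous term cannot cancel, because $\re\lambda\ge0$. Thus
\begin{equation}\label{low1}
\norm w_{\xi,\lambda}\lesssim\zeta+\norm F^*_{\xi,\lambda}.
\end{equation}
For $|\lambda|\le1$, take $\varphi=\cP[e_ie^{i\xi\cdot x}]$. By \eqref{PB}, Lemma \ref{Lem-long} and \eqref{low1},
\[
q(w)=-i\big(d\xi_1,\tfrac13h_0^3k\big)\eta+O\big((|\xi|+|\lambda|)\zeta+\norm F^*_{\xi,\lambda}\big).
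\]
Insert this into $\lambda\eta+i\xi\cdot q(w)=0$. By (S1), $|\lambda+d\xi_1^2+\frac13h_0^3k^2|\gtrsim|\xi|^2$. Hence $\zeta\lesssim(|\xi|+|\lambda|)\zeta+\norm F^*_{\xi,\lambda}$, which proves \eqref{fiber} for $|\xi|,|\lambda|\le r_1$ with some $r_1>0$. For $|\lambda|\ge r_1$ the kinematic equation gives $\zeta\lesssim r^2r_1^{-1}\norm w$, and \eqref{fiber} follows from \eqref{low1} if $r$ is small. We now fix $r$.

\emph{Step 2: $|\xi|\ge r$.} We pass to the Eulerian perturbation, that is, to the good unknown of \cite{Al}. It is the variation of $Mv$ minus $(u^0)'zE\eta\,e_1$. With $M_0=\operatorname{diag}(h_0^{-1},h_0^{-1},1)$ it equals
\begin{equation}\label{good}
\dot u=M_0\big(w+(\p_z\Psi,0,-\p_1\Psi)\big),\qquad \Psi=\big(c_0P-zu^0(h_0z)\big)E\eta .
\end{equation}
For smooth states, the left side of \eqref{weak} pairs $M\varphi$ with the residuals of the momentum equation and of the stress condition. These residuals vanish at the Nusselt solution. So $\cA^0U(\varphi)$ is the weak form of \eqref{OS}, with $\lambda-ic_0\xi_1$ in place of $\lambda$, tested with $M_0\varphi$.

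In other words, $(\eta,\dot u)$ solves \eqref{rest} with $\ell=h_0$, $R=1$, $\sigma'=\sigma$, with $\lambda'=\lambda+i\xi_1(u^0(h_0)-c_0)$ in place of $\lambda$, and with right-hand side
\begin{equation}\label{lot}
F(M_0^{-1}\varphi)-\big(i\xi_1(u^0-u^0(h_0))\dot u+(u^0)'\dot u_3e_1,\varphi\big)+\kappa\eta\bar\varphi_1(h_0).
\end{equation}
The norms defined with $\lambda$ and with $\lambda'$ are equivalent, so Lemma \ref{Lem-rest} gives
\begin{equation}\label{garding}
\norm{\dot u}_{\xi,\lambda}+\jb\xi^{3/2}|\eta|\lesssim\norm F^*_{\xi,\lambda}+\norm{\dot u}+|\eta| .
\end{equation}
If $|\xi|+|\lambda|$ is large, the last two terms are absorbed; when $\xi$ stays bounded we use $\lambda'\eta=\dot u_3(h_0)$ for this.

They can also be dropped on the remaining compact set of $(\xi,\lambda)$. Otherwise there would be a sequence of solutions with $F\to0$ and $\norm{\dot u}+|\eta|=1$. By \eqref{garding} and Rellich's theorem, a subsequence would converge to a nontrivial weak solution of \eqref{OS} with $|\xi|\ge r$ and $\re\lambda\ge0$. (In this limit one keeps the horizontal components of the test field fixed.) This contradicts (S2).

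Finally, the $\Psi$-term in \eqref{good} has $\norm\cdot_{\xi,\lambda}$-norm at most
\[
C\big(\jb\xi^{3/2}+|\lambda'|\jb\xi^{1/2}\big)|\eta|\lesssim\jb\xi^{3/2}|\eta|+\norm{\dot u}_\xi .
\]
This proves \eqref{fiber}.
\end{proof}

The term $\delta\norm\eta$ in \eqref{diss} contains the compression by the bore. To control it at low frequencies we need laws for the two fluxes $(q_1,q_2)=q(w)$.

\begin{Lem}\label{Lem-flux}
Let $\re\lambda\ge0$, $|\lambda|,|k|\le1$ and $\cA U=F$. Put $\mathsf F=\norm F^*_\lambda+[F]$, and define $r_1,r_2$ by
\begin{equation}\label{fluxlaw}
q_1=a\eta-d\eta'+r_1,\qquad q_2=-ikd_\perp\eta+r_2 .
\end{equation}
Then
\[
[r_1]\lesssim\cD_\lambda(U)+\delta\norm\eta+\mathsf F,\qquad [r_2]+\norm{r_2}_{H^1}\lesssim|k|\norm U_\lambda+\mathsf F .
\]
\end{Lem}

\begin{proof}
Test $\cA U=F$ with $\cP[d_\perp\psi e_1]$. The term with $\lambda$ is $O(\norm w\norm\psi_\cT)$. By \eqref{PB}, \eqref{rules}, \eqref{loc} and Lemma \ref{Lem-long},
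\[
\big[q_1+d_\perp g'(\hh)\eta+(d+\alpha)\eta'\big]\lesssim\cD_\lambda(U)+\delta\norm\eta+\mathsf F .
\]
By \eqref{prof}, $d_\perp g'(\hh)=-a+3\hh^{-1}(f(\hh)-c\hh-b)=-a+O(|\hh'|)$. Since $\delta^{-1/2}\norm{\hh'\eta}_{L^1}+[\alpha\eta']\lesssim\delta\norm\eta$, the bound on $r_1$ follows.

Next split $U=U^e+U^o$ into its even and odd parts. Let $\cA_*$ be the operator $\cA$ at $k=0$, so that $\norm{(\cA-\cA_*)U}^*_\lambda\lesssim|k|\norm U_\lambda$. The functional $\cA_*U^o$ vanishes on even fields and equals $\cA_*U$ on odd ones. Lemma \ref{Lem-diss}, applied to $U^o$ at $k=0$, therefore gives
\begin{equation}\label{odd}
\norm{U^o}_\lambda\lesssim|k|\norm U_\lambda+\norm F^*_\lambda .
\end{equation}
This bounds $\norm{r_2}_{H^1}$.

Now take $\varphi=\cP[d_\perp\psi e_2]$. As in the first paragraph,
\[
|\cA U^o(\varphi)-(q_2,\psi)|\lesssim\norm{U^o}_\lambda\norm\psi_\cT .
\]
The terms $\lambda(\G^sw^e,\varphi)$ and $\cL^{\rm loc}U^e(\varphi)$ vanish at $k=0$. Their $k$-derivatives are $O(\norm U_0\norm\psi_\cT)$, by the proof of Lemma \ref{Lem-multi} and the smooth dependence of $Y(U^e)$ and $\varphi$ on $k$. Together with Lemma \ref{Lem-long} 3), this gives
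\[
|\cA U^e(\varphi)-(ikd_\perp\eta,\psi)|\lesssim|k|\norm U_0\norm\psi_\cT .
\]
Adding the last two estimates and using \eqref{odd} bounds $[r_2]$.
\end{proof}

To deal with the source $\mu$, put
\[
U^\mu=(\phi,-\cB[\nabla\phi]),\qquad\phi=(\lambda-\Delta_x)^{-1}\mu .
\]
This pair satisfies the first equation of \eqref{res}. By \eqref{PB},
\begin{equation}\label{lift}
\norm{U^\mu}_\lambda\lesssim\jb\lambda^{1/2}\Lambda_0^{-1}|\mu|_{5/2},\qquad\norm{U^\mu}_\lambda\lesssim(1+\Lambda_0^{-1})|\mu|_{1/2}.
\end{equation}
Applying Lemma \ref{Lem-diss} to $U-U^\mu$, we see that every solution of \eqref{res} satisfies
\begin{equation}\label{diss2}
\cD_\lambda(U)\lesssim\delta\norm\eta+\Gamma .
\end{equation}

\begin{Lem}\label{Lem-anti}
There is $\epsilon_0>0$ such that \eqref{main} holds for solutions of \eqref{res} whenever $\epsilon:=\delta+|\lambda|+|k|\le3\epsilon_0$.
\end{Lem}

\begin{proof}
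Let $\Lambda(x_1)=\lambda+k^2d_\perp(x_1)$. Since $\re\lambda\ge0$,
\[
|\Lambda|\sim\Lambda_0,\qquad\re\Lambda\gtrsim k^2,\qquad \mm(\Lambda_0/\Lambda)\lesssim1,\qquad|\Lambda'/\Lambda|+|(\Lambda'/\Lambda)'|\lesssim|\hh'| .
\]
Define
\[
\Phi=-\frac{q_1}\Lambda\in H^2(\R),\qquad r_0=\frac{\mu-ikr_2}\Lambda .
\]
Then the equation $\lambda\eta+q_1'+ikq_2=\mu$ and the laws \eqref{fluxlaw} become
\begin{equation}\label{anti}
\eta=\Phi'+\frac{\Lambda'}\Lambda\Phi+r_0,\qquad \Lambda\Phi+a\eta-d\eta'=-r_1 .
\end{equation}
For $k=0$ and $\mu=0$, $\Phi$ is the anti-derivative of $\eta$.

Put
\[
K=\norm\eta+\Gamma,\qquad T=\delta^{1/2}\norm\Phi_{L^\infty}+|k|\norm\Phi,\qquad\mathcal E=\epsilon(K+T)^2+\Gamma(K+T).
\]
By \eqref{diss2}, $\norm U_\lambda\lesssim K$. Lemma \ref{Lem-flux}, \eqref{rules} and $k^2\le\Lambda_0$ then give
\begin{equation}\label{sizes}
[r_1]+\norm\eta_\cT\lesssim\epsilon K+\Gamma,\qquad [r_0]+\norm{r_0}_{H^1}\lesssim K .
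\end{equation}
From the first equation of \eqref{anti} and $|\lambda|\norm\Phi\lesssim\norm{q_1}$ we get
\begin{equation}\label{PhiT}
\norm{\Phi'}_{H^1}\lesssim K+\delta T,\qquad\norm\Phi_\cT\lesssim K+T .
\end{equation}

Let $\varpi(x_1)$ be real with $\mm(\varpi)\lesssim1$. Multiply the second equation of \eqref{anti} by $\varpi\bar\Phi$, integrate, and use the first equation. The real part is
\begin{equation}\label{identity}
\begin{aligned}
&\int\varpi\Big(\re\Lambda\,|\Phi|^2+\frac{|a'|}2|\Phi|^2+d|\eta|^2\Big)-\frac12\int a\varpi'|\Phi|^2+d\re\int\varpi'\eta\bar\Phi\\
&\qquad=-\re\int\varpi r_1\bar\Phi-\re\int\varpi\Big(\frac{\Lambda'}\Lambda\Phi+r_0\Big)\big(a\bar\Phi-d\bar\eta\big).
\end{aligned}
\end{equation}
By \eqref{prof}, \eqref{rules}, \eqref{sizes} and \eqref{PhiT}, the right-hand side is bounded by a constant times
\[
[r_1]\norm\Phi_\cT+\delta^2\norm\Phi_{L^\infty}^2+\delta^{3/2}\norm\Phi_{L^\infty}\norm\eta+[r_0]\big(\delta\norm\Phi_\cT+\norm\eta_\cT\big)\lesssim\mathcal E .
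\]
The choice $\varpi=1$ gives
\begin{equation}\label{first}
\int\big(\re\Lambda+|a'|\big)|\Phi|^2+\norm\eta^2\lesssim\mathcal E .
\end{equation}
In particular $K^2+k^2\norm\Phi^2\lesssim\mathcal E$.

To bound $\sup|\Phi|$ we use a bounded weight, in the spirit of \cite{G86}. Let $|\Phi|$ attain its maximum at $x_0$. Let $\chi(x_1)=\chi_0(\delta(x_1-x_0))$, where $\chi_0\in C_c^\infty$ is fixed and equals $1$ on $[-1,1]$. Take
\[
\varpi(x_1)=-\int_{-\infty}^{x_1}a\chi^2 ,
\]
which satisfies $\mm(\varpi)\lesssim1$. The first integral in \eqref{identity} is $O(\mathcal E)$ by \eqref{first}. Hence $\norm{a\chi\Phi}^2\lesssim\mathcal E+\norm\eta\norm{a\chi\Phi}$, and so $\norm{a\chi\Phi}^2\lesssim\mathcal E$. Since $a^2+|a'|\gtrsim\delta^2$, we conclude from \eqref{PhiT} and \eqref{first} that
\[
\delta|\Phi(x_0)|^2\lesssim\delta^2\int_{|x_1-x_0|\le1/\delta}|\Phi|^2+\norm{\Phi'}^2\lesssim\mathcal E .
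\]
Altogether $(K+T)^2\lesssim\epsilon(K+T)^2+\Gamma(K+T)$. For small $\epsilon_0$ this gives $\norm U_\lambda\lesssim K\lesssim\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop}]
Let $\delta\le\epsilon_0$. If $|\lambda|,|k|\le\epsilon_0$, then \eqref{main} is Lemma \ref{Lem-anti}. Otherwise we may assume $\mu=0$, by \eqref{lift}. If $|k|\ge\epsilon_0$, the transversal Poincar\'e inequality gives
\[
\norm\eta\le\epsilon_0^{-1}\norm{\p_2\eta}\le\epsilon_0^{-1}\cD_\lambda(U).
\]
If $|\lambda|\ge\epsilon_0$, the kinematic equation gives $\norm\eta\lesssim\epsilon_0^{-1}\cD_\lambda(U)$. In both cases the last term of \eqref{diss} is absorbed for small $\delta$, and \eqref{main} follows.

For $\Lambda_0\ge\gamma$ we have $[F]\le C_\gamma\norm F^*_\lambda$. So \eqref{crude} follows from \eqref{main}, applied to $U-U^\mu$, and \eqref{lift}.

It remains to prove solvability. First let $\delta=0$, $\lambda=1$ and $\mu=0$. For each $\xi\ne0$, problem \eqref{rest} with the parameter $\lambda'$ is solvable by the Lax-Milgram lemma after eliminating $\eta$. The additional terms in \eqref{lot} are compact, so \eqref{fiber} and the Fredholm alternative give solvability at this $\xi$. By \eqref{fiber}, $\eta=\tr w$ and \eqref{lift}, the operator in \eqref{res} is then invertible, uniformly in $k$. By \eqref{close} it stays invertible for small $\delta$. The method of continuity in $\lambda$, based on \eqref{crude}, completes the proof.
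\end{proof}

\section{Existence of the bore}\label{S6}

\begin{proof}[Proof of Theorem \ref{Thm} 1)]
We take $k=0$ and the background $(\hh,0)$. Let $X$ be the Hilbert space of real even pairs $U$ with $\tr w=0$ and $\norm U_0<\infty$. Let $X^\sharp$ be the space of real functionals which vanish on odd fields and for which $\norm F_\sharp=\norm F_0^*+[F]$ is finite, the bracket being taken at $\lambda=0$.

For $0<\lambda\le1$ and $\mu=0$, let $R_\lambda F$ be the solution of \eqref{res}. It is real and even by uniqueness, and $\norm{R_\lambda F}_0\lesssim\norm F_\sharp$ by \eqref{main}. Let $R_0F$ be the weak limit of $R_{1/n}F$ along a fixed free ultrafilter. Then $R_0:X^\sharp\to X$ is linear, its norm is bounded independently of $\delta$, and $\cL R_0F=F$.

We next estimate the error of the ansatz. At $(\hh,0)$ we have $Y=(0,Z(\nabla\hh,0))$ and $\norm Y_\LL\lesssim\delta^{3/2}$. Hence $\norm{\cS(\hh,0)}^*_0\lesssim\delta^{3/2}$. By \eqref{series} and Lemmas \ref{Lem-multi} and \ref{Lem-long},
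\[
[\cS(\hh,0)]\lesssim\big[g(\hh)+d_\perp^{-1}(d+\alpha)\hh'\big]+\delta^{3/2}.
\]
The function in the bracket is $O(\delta|\hh'|)$ by \eqref{prof}, so its $L^1$ norm is $O(\delta^2)$. Thus $\norm{\cS(\hh,0)}_\sharp\lesssim\delta^{3/2}$.

Write $\cS((\hh,0)+U)=\cS(\hh,0)+\cL U+\mathcal Q(U)$. By Lemma \ref{Lem-multi}, for small $U$ and $\tilde U$,
\[
\norm{\mathcal Q(U)-\mathcal Q(\tilde U)}_\sharp\lesssim\delta^{-1/2}\big(\norm U_0+\norm{\tilde U}_0\big)\norm{U-\tilde U}_0 .
\]
Hence $U\mapsto-R_0(\cS(\hh,0)+\mathcal Q(U))$ is a contraction of the ball of radius $C_1\delta^{3/2}$ in $X$, for a suitable $C_1$ and small $\delta$. Its fixed point $U^s$ gives a steady solution $(h^s,\mathbf w^s)=(\hh,0)+U^s$ of \eqref{abstract}, which tends to $(h_\pm,0)$ as $x_1\to\pm\infty$. It is a background with this $C_1$, and from now on $\cL$ and $\G^s$ refer to it.

For regularity we use the parameter trick of \cite{An}. Let $J$ be a fixed mollifier in $x_1$, and consider the analytic map
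\[
U\mapsto\big(\cS((\hh,0)+U),J\eta\big)
\]
from a neighborhood of $U^s$ in $X$ to the space with norm $\norm\cdot^*_0+\norm\cdot$. Its derivative at $U^s$ is bounded below, by \eqref{diss} and $\norm\eta\le\norm{J\eta}+C\norm{\eta'}$. Both spaces are Hilbert spaces, so the map has a smooth local left inverse. It sends the continuous curve $r\mapsto(h^s(\cdot+r)-\hh,\mathbf w^s(\cdot+r))$ to a smooth curve, because $\cS$ is translation invariant. So the first curve is smooth too, and $\p_1^j(h^s,\mathbf w^s)\in X$ for all $j\ge1$.

In particular the surface is smooth with bounded derivatives, $u^s$ is bounded, and $\nabla u^s$ is uniformly locally in $L^2$. Iterating Stokes regularity on cells of unit length bounds all derivatives of $u^s$ and of the pressure $p^s$.
\end{proof}

\section{Time-asymptotic stability}\label{S7}

We now fix $\delta$ and allow constants to depend on it. Write $(h,\mathbf w)=(h^s,\mathbf w^s)+U$. Then \eqref{abstract} reads
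\begin{equation}\label{pert}
\p_t\eta=\tr w,\qquad \mathcal M(U):=\G^s\p_tw+\cL U+\cN(U)=0 .
\end{equation}
Here $\cN(U)$ is obtained by inserting $Y=Y^s+Y(U)$ in \eqref{series}. It consists of the terms of $\cS_n$ with at least two arguments $Y(U)$, and the terms of $\G_n\p_tw$ with at least one.

Let a hat denote the Fourier transform in $(t,x_2)$, with dual variables $(\tau,k)$, and take $\lambda=i\tau$. With the weights of Lemma \ref{Lem-conv}, define
\[
\norm U_{\mathbb X}=\operatorname*{ess\,sup}_{\tau,k}\frac{\varrho^2}\omega\norm{\hat U}_{i\tau},\qquad
\norm F_{\mathbb Y}=\operatorname*{ess\,sup}_{\tau,k}\frac{\varrho}\omega\big(\norm{\hat F}^*_{i\tau}+[\hat F]\big).
\]
Since $\varrho^{-2}\omega\in L^1$, elements of $\mathbb X$ are continuous in $t$. We call a function \emph{causal} if it vanishes for $t<0$. The causal elements form a closed subspace of $\mathbb X$.

\begin{Lem}\label{Lem-nonlin}
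If $U$ and $\tilde U$ are small in $\mathbb X$, then
\[
\norm{\cN(U)-\cN(\tilde U)}_{\mathbb Y}\lesssim\big(\norm U_{\mathbb X}+\norm{\tilde U}_{\mathbb X}\big)\norm{U-\tilde U}_{\mathbb X}.
\]
\end{Lem}

\begin{proof}
Products become convolutions in $(\tau,k)$. The factors $Y^s$ have frequency zero and small norm, so the series below converge geometrically.

Consider a term of $\cS_n$ with $j\ge2$ arguments of unit norm in $\mathbb X$. By Lemma \ref{Lem-multi}, both $\norm\cdot^*_0$ and $[\,\cdot\,]$ of its transform are bounded by $C^n\delta^{-1/2}\norm{Y^s}_\LL^{n-j}$ times the $j$-fold convolution of $\varrho^{-2}\omega$, with $C$ independent of $\delta$. By Lemma \ref{Lem-conv} this convolution is at most $C^j\varrho^{-1}\omega$.

For the terms with $\G_n$, note that $|\tau|\norm{\hat w}_{\LL_0}\lesssim\jb\tau^{1/2}\omega\norm U_{\mathbb X}$. By the same two lemmas, their transforms are $O(\jb\tau^{1/2}\omega)$ in $\LL_0\cap L^1$. This suffices, because the functional $(\phi,\cdot)$ satisfies
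\begin{equation}\label{bulk}
\norm{(\phi,\cdot)}^*_{i\tau}+[(\phi,\cdot)]\lesssim\jb\tau^{-1/2}\norm\phi_{\LL_0\cap L^1}.
\end{equation}
Summing the series and using multilinearity gives the claim.
\end{proof}

\begin{Lem}\label{Lem-lin}
Let $F$ and $\mu$ be causal, and suppose that $|\hat\mu|_{5/2}+\norm{\hat\mu}_{L^1}\le\beta\jb\tau^{1/2}\omega$. Then the system
\[
\p_t\eta-\tr w=\mu,\qquad\G^s\p_tw+\cL U=F
\]
has a unique solution in $\mathbb X$. It is causal, and $\norm U_{\mathbb X}\lesssim\norm F_{\mathbb Y}+\beta$.
\end{Lem}

\begin{proof}
The transformed system is \eqref{res}. The bound follows from \eqref{main}, since
\[
1+|k|/\Lambda_0\lesssim\varrho^{-1},\qquad\jb\tau/\Lambda_0\lesssim\varrho^{-2}.
\]
For almost every $k\ne0$, both $\norm{\hat F}^*_0$ and $|\hat\mu|_{1/2}$ are in $L^2_\tau$. For such $k$, by \eqref{crude}, the solution operator is analytic in $\re\lambda>0$ and is bounded and continuous on $\re\lambda\ge0$. Causality follows from the Paley-Wiener theorem.
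\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm} 2)]
\emph{Initial data.} Let $U^\ini=(\eta^\ini,w^\ini)$ be the initial perturbation. The spaces $W^{j,1}$ with $j\ge3$ are algebras, $E$ is bounded from $W^{j,1}(\R^2)$ to $W^{j,1}(S)$, and the bore has bounded derivatives. Hence $w^\ini$ is $O(\nu)$ in $W^{13,1}(S)$, and $\tr w^\ini$ is $O(\nu)$ in $W^{12,1}(\R^2)$.

We claim that the functional $\cS((h^s,\mathbf w^s)+U^\ini)$ is given by a function $\phi^\ini$ which is $O(\nu)$ in $W^{11,1}(S)$. Let $\pi$ be the difference between the surface values of $h-\sigma\mathcal K(h)+N\cdot\D uN/|N|^2$ for the data and for the bore. It is $O(\nu)$ in $W^{12,1}$. Define a pressure by $p\circ\Theta_{h^\ini}=p^s\circ\Theta_{h^s}+E\pi$. Since the tangential stress of $u^\ini$ vanishes, the data satisfy the stress condition in \eqref{NS} with this pressure. So integration by parts in \eqref{weak} leaves no boundary term. The remaining integrand vanishes for the bore, and the claim follows.

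Since $W^{1,1}\subset L^2$ in the variables $(x_1,z)$, the transforms in $x_2$ satisfy
\begin{equation}\label{data}
\norm{\hat U^\ini}_0+\norm{(\hat\phi^\ini,\hat w^\ini,Y(\hat U^\ini))}_{\LL_0\cap L^1}+|(\hat\eta^\ini,\tr\hat w^\ini)|_{5/2}+\norm{\tr\hat w^\ini}_{L^1}\lesssim\nu\jb k^{-4}.
\end{equation}

\emph{Global existence.} Fix $\chi\in C_c^\infty(\R)$ with $\chi=1$ near $0$, and put $U^\flat=\chi(t)U^\ini$. Then $\norm{U^\flat}_{\mathbb X}\lesssim\nu$. We look for $U=U^\flat+U^1$, with $U^1$ causal and
\begin{equation}\label{fix}
\begin{cases}
\p_t\eta^1-\tr w^1=\mathbf 1_{t>0}\big(\chi\tr w^\ini-\chi'\eta^\ini\big),\\
\G^s\p_tw^1+\cL U^1=-\mathbf 1_{t>0}\mathcal M(U^\flat)+\cN(U^\flat)-\cN(U^\flat+U^1).
\end{cases}
\end{equation}
Such a $U$ solves \eqref{pert} for $t>0$ and has the right initial value. Both right-hand sides are causal. By \eqref{data}, the first satisfies the hypothesis of Lemma \ref{Lem-lin} with $\beta\lesssim\nu$.

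Near $t=0$ we have $\mathcal M(U^\flat)=\phi^\ini$. So $\mathbf 1_{t>0}\mathcal M(U^\flat)$ is the sum of $\mathbf 1_{t>0}\chi\phi^\ini$ and a functional which is smooth and compactly supported in $t$. The first part is $O(\nu)$ in $\mathbb Y$ by \eqref{bulk} and \eqref{data}. So is the second, by \eqref{data}, Lemma \ref{Lem-multi} and two integrations by parts in $t$. Here the $L^1$ bound on $Y(\hat U^\ini)$ controls the bracket of the linear term.

Lemmas \ref{Lem-nonlin} and \ref{Lem-lin} now show that \eqref{fix} defines a contraction on the causal elements with $\norm{U^1}_{\mathbb X}\le C\nu$, provided that $\nu_0$ is small.

\emph{Large-time behavior.} By Lemma \ref{Lem-conv},
\[
\big\lVert\jb k^3\norm{\hat U(\tau,k)}_0\big\rVert_{L^2_k}\lesssim\nu\min\{|\tau|^{-3/4},|\tau|^{-3/2}\}.
\]
The right side belongs to $L^{r'}(d\tau)$ for $1\le r'<4/3$. Let $\mathcal X$ be the Hilbert space of pairs on $\R^2$ defined by the norm on the left. The Riemann-Lebesgue lemma and the Hausdorff-Young inequality for Hilbert-valued functions show that $U$ is continuous with values in $\mathcal X$, tends to zero as $t\to+\infty$, and is $O(\nu)$ in $L^r(\mathcal X)$ for $4<r\le\infty$.

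The functions with three horizontal derivatives in $H^1(S)$ form an algebra contained in $L^\infty$, and $u\circ\Theta_h=Mv$ is an analytic function of arguments of the first kind. Hence $\mathbf e(t)\lesssim\norm{U(t)}_{\mathcal X}$, and \eqref{behavior} follows.

Moreover, $h(t)$ is bounded in $C^3$, and $\p_tw\in L^2((0,\infty)\times S)$ because $\jb\tau^{1/2}\omega\in L^2$. Stokes regularity, applied to \eqref{weak} at almost every time, yields a pressure and shows that $\nabla^2u$ and $\nabla p$ are locally square integrable up to the boundary. So the solution is strong.

\emph{Uniqueness.} Let $\mathbb H$ be the space with norm $\big\lVert\jb\tau^{3/4}\jb k\norm{\hat U}_{i\tau}\big\rVert_{L^2_{\tau,k}}$. In the corresponding spatial norms, $U$ is then $H^{3/4}$ and $w$ is $H^{5/4}$ in time. The uniqueness class consists of the solutions whose perturbation agrees on each interval $[0,T]$ with an element of $\mathbb H$. It contains our $U$.

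Let $U+D$ be another such solution with the same data. Since $D(0)=0$, we may extend $D$ by zero to $t<0$. Suppose that $D=0$ for $t\le t_0$. For $0<r<1$, let $n(r)$ be the infimum of $\norm{\tilde D}_{\mathbb H}$ over all $\tilde D$ which agree with $D$ for $t<t_0+r$. If $\tilde D$ agrees with $D$ for $t<t_0+1$, then $\tilde D-\tilde D(\cdot-r)$ competes in this infimum. Hence $n(r)\to0$ as $r\to0$.

For a small competitor $\tilde D$, the functional $F=\cN(U)-\cN(U+\tilde D)$ vanishes for $t<t_0$ and satisfies
\[
\big\lVert\jb\tau^{3/4}\jb k\norm{\hat F}^*_{i\tau}\big\rVert_{L^2_{\tau,k}}\lesssim\big(\nu+\norm{\tilde D}_{\mathbb H}\big)\norm{\tilde D}_{\mathbb H}.
\]
This follows as in Lemma \ref{Lem-nonlin}, now using the product rules $H^{3/4}\cdot H^{3/4}\subset H^{3/4}$ and $H^{3/4}\cdot H^{1/4}\subset H^{1/4}$ in $t$, and $H^1\cdot H^1\subset H^1$ in $x_2$. The part of $\hat U$ in $\{\varrho<1\}$ is integrable with bounded support, and is handled by Young's inequality.

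Solve the linear problem with this $F$ and $\mu=0$ on the line $\re\lambda=1$, using \eqref{crude}, and cut the solution off smoothly after time $t_0+1$. By causality the result agrees with $D$ for $t<t_0+r$. Therefore $n(r)\le C(\nu+n(r))n(r)$, so $n(r)=0$ for small $r$. Thus $D$ vanishes beyond $t_0$, and by continuation $D\equiv0$.
\end{proof}

\appendix

\section{Linear stability of thin layers}\label{AppA}

We prove Lemma \ref{Lem-thin}. Condition (S1) holds as soon as $c_*<5/2$. In \eqref{OS}, measure lengths, $\eta$, $\dot p$ and $\lambda$ in units of $h_0$, and velocities in units of $h_0^2$. The depth becomes $1$ and $u^0$ becomes $\kappa(y-y^2/2)$. The inertial terms acquire the factor $R=h_0^3\le h_*^3$, and $\sigma$ becomes $\sigma'=\sigma h_0^{-2}\ge\sigma h_*^{-2}$. Constants below depend only on $\sigma$ and $h_*$.

Let $(\eta,\dot u)$ be a solution with $\xi\ne0$ and $\re\lambda\ge0$. Define $u^*\in V_\xi$ by
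\[
\tfrac12(\D u^*,\D\varphi)=\bar\varphi_1(1)\qquad\text{for all }\varphi\in V_\xi .
\]
Then $\norm{u^*}_\xi\lesssim1$ and $|u_3^*(1)|\lesssim|\xi|$. This problem is invariant under $(u_\parallel,u_3)\mapsto(\bar u_\parallel,-\bar u_3)$, so $u_3^*$ is purely imaginary. Put
\[
u=\dot u-\kappa\eta u^*,\qquad\lambda'=\lambda+\tfrac i2\kappa\xi_1-\kappa u^*_3(1).
\]
Then $\re\lambda'=\re\lambda$, and $(\eta,u)$ solves \eqref{rest} with the parameter $\lambda'$ and
\[
F(\varphi)=-R\big((\lambda-\lambda'+i\xi_1u^0)\dot u+(u^0)'\dot u_3e_1+\kappa\lambda'\eta u^*,\varphi\big).
\]
We have $|\lambda-\lambda'|\lesssim\kappa|\xi|$, $\norm{\dot u_3}\le|\xi|\norm{\dot u}\lesssim\norm u_\xi+\kappa\zeta$ and $|\lambda'\eta|\lesssim\norm u_\xi$. Lemma \ref{Lem-rest} therefore gives
\[
\norm u_\xi+\zeta\lesssim R\kappa(1+\kappa)\big(\norm u_\xi+\zeta\big).
\]
If $c_*$ is small, then $u=0$ and $\eta=0$. This proves (S2). \qed

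\section{Long waves}\label{AppB}

We prove Lemma \ref{Lem-long}. The integrand of $\cS_1$ is
\[
g'(\hh)\phi\bar\varphi_1+A_Z(z,\hh,0)Z\cdot\bar\varphi+B_Z(z,\hh,0)Z:\overline{\nabla\varphi}.
\]
Once $w_3$ is expressed through $w_\parallel$, $Z$ is a horizontal Fourier multiplier with smooth symbol applied to $(\nabla\eta,w_\parallel)$. Let $Z^0$ be obtained by evaluating this symbol at $\xi=0$. Then
\[
Z=Z^0+\p_1Z^1+\p_2Z^2,\qquad\norm{Z^j}\lesssim|\nabla\eta|_{1/2}+\norm w_{\LL_1}.
\]
Indeed, we use Taylor's formula for $|\xi_1|\le1$ and divide by $i\xi_1$ otherwise.

Among the components of $(\varphi,\nabla\varphi)$, all except $\varphi_\parallel$ and $\p_z\varphi_\parallel$ are horizontal derivatives, since $\varphi_3=-\dv_x\int_0^z\varphi_\parallel$. Let $\mathcal R$ collect the terms that contain such a component or one of $\p_1Z^1$, $\p_2Z^2$. Then 1) follows from \eqref{rules}.

To find the remaining terms, we evaluate the integrand of \eqref{weak} for affine $h$ and for $\mathbf w=(w_\parallel(z),0)$, $\varphi=(\varphi_\parallel(z),0)$, and keep the part linear in $(\nabla h,\mathbf w)$. For such states $\theta=zh$ and $\tr\mathbf w=0$.
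\begin{itemize}
\item The capillary term vanishes, and gravity gives $\nabla h\cdot\varphi_\parallel$.
\item The $(i,3)$ entries of $\D^\theta u$ and $\D^\theta(M\varphi)$, $i=1,2$, are $h^{-2}\p_zv_i$ and $h^{-2}\p_z\varphi_i$ up to $O(|\nabla h|^2)$. The remaining entries are $O(|\nabla h|)$. So viscosity gives $h^{-3}\p_zw_\parallel\cdot\p_z\varphi_\parallel$.
\item The acceleration vanishes when $\nabla h=0$, so we may compute it with $\mathbf w=0$. Let $Q=ch+b$. Then $u_1=QP'/h$, $u_2=0$ and
\[
(u-ce_1)\cdot\nabla^\theta=(u_1-c)\p_1+ch^{-1}(z-P)\,\p_1h\,\p_z .
\]
The vertical acceleration is $O(|\nabla h|^2)$. So inertia gives $\iota\,\p_1h\,\varphi_1$, where
\[
\iota(z,h)=\Big(\frac{QP'}h-c\Big)\Big(\frac ch-\frac Q{h^2}\Big)P'+\frac{cQ}{h^2}(z-P)P''.
\]
\end{itemize}
This proves \eqref{long}.

For $\delta=0$ we have $h=h_0$, $c=\kappa h_0^2$ and $Q=\kappa h_0^3/3$. Since
\[
\int_0^1P'^2=\frac65,\qquad\int_0^1P'^3=\frac{54}{35},\qquad\int_0^1(z-P)P'P''=\frac6{35},
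\]
we recover the coefficient of \cite{Ben}:
\[
\int_0^1\iota P'\,dz=\kappa^2h_0^3\Big(\frac29\cdot\frac{54}{35}-\frac23\cdot\frac65+\frac13\cdot\frac6{35}\Big)=-\frac25\kappa^2h_0^3 .
\]
As $\iota$ is smooth in $(h,c,b)$, assertion 2) follows from \eqref{prof}.

Finally, let $U$ be even and $\varphi=\cP[\psi e_2]=(0,P'\psi,-ikP\psi)$. The integrand of $\cS_1(Y(U))(\varphi)$ vanishes at $k=0$. So it equals $k$ times a finite sum of terms $\alpha(z,\hh)\,(mU)\,\overline{\p_1^j\psi}$ with $j\in\{0,1\}$, where each $m$ is a multiplier with symbol smooth in $(\xi_1,k)$ and $\norm{mU}\lesssim\norm U_0$. Expand $m=m(0)+i\xi_1m_1+km_2$ as before. By \eqref{rules}, all terms are $O(|k|\norm U_0\norm\psi_\cT)$, except those with $j=0$ and symbol $m(0)$.

These last terms are found by taking the state and the test field independent of $x_1$. Then $u=(u_1,0,0)$ has no acceleration, and $\D^\theta u$ has nonzero entries only in its first row and column, where $\D^\theta(M\varphi)$ vanishes. The capillary term is $O(k^3)$. Only the gravity term $ik\eta\bar\varphi_2$ remains, and its integral is $ik(\eta,\psi)$. This proves 3). \qed

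\end{document}
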